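\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\dep}{\mathrm{depth}}
\newcommand{\Os}{O^{*}}

\title{An Efficient Approximation Scheme for Capacitated Vehicle Routing\\
on Graphs of Bounded Treewidth, in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Capacitated Vehicle Routing Problem (CVRP) asks for a shortest collection of tours through a depot that serve all clients, with at most $Q$ units of demand on each tour. For unit demands and arbitrary $Q$ on graphs of treewidth $k$, Jayaprakash and Salavatipour gave a $(1+\eps)$-approximation in time $n^{O(k^2\log^3n/\eps^2)}$, and Mathieu and Zhou later gave a PTAS for trees. We give a randomized $(1+\eps)$-approximation for treewidth $k$ in time $f(k,\eps)\,n^{1+o(1)}$, and a deterministic one in time $f(k,\eps)\,n^{O(1)}$. The capacity is never violated, and the exponent of $n$ depends on none of $k$, $\eps$ and $Q$. The randomized algorithm remains almost linear when $k$ grows as a small power of $\log n$. Both schemes extend to splittable demands with capacity up to $2^{2^{(\log n)^{0.99}}}$.
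\end{abstract}

\section{Introduction}

The Capacitated Vehicle Routing Problem (CVRP), which goes back to Dantzig and Ramser \cite{DR}, models serving clients from a depot with vehicles of limited size. The input is a connected graph $G=(V,E)$ on $n$ vertices with nonnegative edge weights $w$, a depot $r\in V$, an integer capacity $Q$, and integer demands $d(v)\ge0$. Vertices of positive demand are \emph{clients}. A solution is a collection of tours through $r$ that together pick up all the demand, at most $Q$ units each. We want to minimize their total length.

In the \emph{unit demand} version every client has demand 1. In the \emph{splittable} version demands are arbitrary and a client may be served by several tours. If splitting is forbidden, the problem contains bin packing and has no approximation scheme even on trees unless $\mathrm P=\mathrm{NP}$, so we consider only the first two versions. They are APX-hard in general metrics \cite{PY} and strongly NP-hard on trees \cite{LLM}.

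When $Q$ is part of the input, the main difficulty is that a full tour has no room for rounding errors. Jayaprakash and Salavatipour \cite{JS} overcame this on graphs of treewidth $k$ in quasi-polynomial time, namely $n^{O(k^2\log^3n/\eps^2)}$ for unit demands. Their scheme also handles splittable demands when $Q$ is quasi-polynomial. Mathieu and Zhou \cite{MZ} then obtained a PTAS for trees, with an exponent that depends on $\eps$, and asked about bounded treewidth. One can ask for more than a PTAS.

\medskip\noindent
\textbf{Question.} Does CVRP with arbitrary capacity have an \emph{efficient} PTAS (EPTAS) parameterized by treewidth, that is, a $(1+\eps)$-approximation in time $f(k,\eps)\,n^{O(1)}$?
\medskip

We show that it does, and that the exponent can be $1+o(1)$. Every $O(1)$ below is an absolute constant.

\begin{theorem}\label{thm:unit}
There is a randomized algorithm that, given $\eps\in(0,1)$ and a unit demand instance with any capacity on a graph of treewidth $k$, returns a feasible solution of expected cost at most $1+\eps$ times the optimum in time
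\[
n\cdot\exp\bigl((k\,2^{1/\eps}\log\log n)^{O(1)}\bigr).
\]
\end{theorem}

Since $ab\le a^2+b^2$, this is at most $f(k,\eps)\,n\exp((\log\log n)^{O(1)})=f(k,\eps)\,n^{1+o(1)}$. There is also a constant $c>0$ such that the time is $n^{1+o(1)}$ for all $k\le(\log n)^c$ and $1/\eps\le c\log\log n$. By the two hardness results above, the dependence on $k$ cannot be polynomial, nor can the dependence on $1/\eps$, unless $\mathrm P=\mathrm{NP}$.

Theorem~\ref{thm:unit} is a special case of our result for splittable demands. Let $D$ be the total demand and let $N=n+D/Q$. Every solution has at least $D/Q$ tours.

\begin{theorem}\label{thm:split}
The guarantee of Theorem~\ref{thm:unit} can be achieved for splittable demands in time
\[
N\cdot(\log NQ)^{(k\,2^{1/\eps}\log\log N)^{O(1)}}.
\]
In particular, the time is $f(k,\eps)\,N^{1+o(1)}$ whenever $Q\le2^{2^{(\log n)^{0.99}}}$.
\end{theorem}

\begin{theorem}\label{thm:det}
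For splittable demands, a $(1+\eps)$-approximate solution can be found deterministically in time $n^{O(1)}\cdot(\log nQ)^{(k\,2^{1/\eps}\log\log n)^{O(1)}}$, where identical tours are output with multiplicities. In particular, unit demand CVRP has a deterministic EPTAS parameterized by treewidth.
\end{theorem}

\subsection{Related Works}

In general metrics, tour partitioning gives a constant factor \cite{HR}; see also \cite{BTV}. For trees, the schemes of \cite{JS,MZ} were preceded by a $4/3$-approximation \cite{Becker} and by a PTAS that exceeds the capacity by a factor $1+\eps$ \cite{BP}.

For treewidth $k$ and small capacity, Becker, Klein and Saulpic \cite{BKS} gave an exact algorithm with time $n^{O(kQ)}$. Cohen-Addad, Filtser, Klein and Le \cite{CFKL} gave a $(1+\eps)$-approximation with time $(Q\eps^{-1}\log n)^{O(kQ/\eps)}n^3$. This is an EPTAS if $Q$ is a parameter too, and our result removes that parameter. D\"oring et al.\ \cite{Doring} studied the parameterized complexity of exact solutions.

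In the Euclidean plane with arbitrary capacity, Das and Mathieu \cite{DM} gave a quasi-polynomial scheme. Its running time was improved in \cite{JS} and then to $n^{O_\eps(\log\log n)}$ by Sitters \cite{Sitters}. Friggstad, Grandoni, Mousavi, Ren and Salavatipour \cite{FGMRS} recently obtained a PTAS. Through embeddings into polylogarithmic treewidth, the algorithm of \cite{JS} gives quasi-polynomial schemes for bounded doubling or highway dimension \cite{JS} and for minor-free graphs \cite{CLPP}.

We use several known ideas. Exchanging parts of tours so that their loads can be rounded is the main tool of \cite{JS}, and descends from linear grouping for bin packing \cite{FL}. Sitters \cite{Sitters} records only the total load of interchangeable paths and balances them afterwards, using the fact that a basic solution leaves few short paths fractional. He also repairs rounded flow values. The reduction to bounded distances and the use of cycle-free solutions come from \cite{ACL}; see also \cite{MZ,Sitters}. Approximate counters in dynamic programs over tree decompositions appear in \cite{Lampis,CFKL}. Our enlarged bags use classical shortcuts in trees \cite{AS}, which Filtser and Le \cite{FiltserLe} applied to decomposition trees.

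\subsection{Overview of our technique}

A state of our dynamic program must fit into $o(\log n)$ bits, so it cannot hold even one arbitrary load or one exact number of tours. Nor can we group the partial tours at each of the $\log n$ levels of a tree decomposition, as \cite{JS} does, because keeping the total loss small would take $\Omega(\log n)$ groups. We optimize instead over relaxed solutions, which we call \emph{plans}. There are three ingredients.

First, we enlarge the bags by a factor $O(\log\log n)$. Every walk then splits into $O(\log\log n)$ \emph{legs}, each with a recursive decomposition of depth $O(\log\log n)$ in which the ends of a piece share a bag with the ends of its parent. We pool the pieces that have the same ends into a few \emph{families} and remember only the total load of each family. Losses accumulate over $O(\log\log n)$ rounds only.

Second, we enforce the capacity exactly, but on a coarse scale. We cut the graph into \emph{cells} that are much smaller than a tour. Each leg reserves an interval of its vehicle's capacity, and the reservations in a cell must cover its demand. We show that the endpoints of these intervals can be taken from short lists computed in advance from the cell demands. After cancelling cycles, the endpoints depend on each other along small trees, and we round them from the leaves up.

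Third, we turn a plan into tours. We expand the families from the top down without changing the load of any tour. In each round only $O(1)$ short pieces per tour resist this, up to factors that we control, and they are cheap to handle because cells are small.

\section{Preliminaries}\label{sec:prelim}

We prove Theorem~\ref{thm:split}. Theorem~\ref{thm:unit} follows because for unit demands $N\le2n$ and we may assume $Q\le n$. It suffices to reach the ratio $1+O(\eps)$. We write $w(u,v)$ for the distance in $G$, $\OPT$ for an optimal solution and $\opt$ for its cost. Tours are output as sequences of pickups. Running times count arithmetic operations, and all numbers have polynomially many bits. A node of a rooted tree is its own ancestor.

\paragraph{Parameters.}
Assume $N\ge16$, and let $\Delta=e^{1/\eps}$ and $\kappa=k\Delta\log\log N$. The notation $\Os(\cdot)$ hides a factor polynomial in $\kappa$. For a large absolute constant $c$, put
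\[
\gamma=1/\lceil\kappa^c\rceil,\qquad \delta=\gamma^3,\qquad K=\gamma^{-4}=1/(\gamma\delta).
\]
In bounds on costs and rounding errors the hidden factors never depend on $\gamma$, so $c$ can be chosen to make every $\Os(\gamma)$ at most $\eps$. In bounds on running time we use $1/\gamma=\Os(1)$.

\paragraph{Bounded distances.}
We follow \cite{Sitters}. Let $\rho$ be the largest distance from $r$ to a client. Clients within $\eps\rho/N$ of $r$ get tours of their own, at total cost at most $2\eps\rho\le\eps\,\opt$. Group the other clients by the value of $\lfloor\eps\ln w(r,v)+\xi\rfloor$, where $\xi$ is uniform in $[0,1)$. Suppose $u$ and $v$ are served consecutively and $w(r,u)\le w(r,v)$. They fall into different groups with probability at most $\eps\,w(u,v)/w(r,u)$, and visiting the depot between them adds at most $2w(r,u)$. So solving the $O(\log N)$ groups separately loses a factor $1+2\eps$ in expectation. After scaling, we may assume that
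\[
1\le w(r,v)\le\Delta\quad\text{for every client }v.
\]
Then $\OPT$ has at most $\opt/2$ tours, and $2D/Q\le\opt\le2\Delta N$.

Let $F$ be a 2-approximate Steiner tree on $r$ and the clients, found in near-linear time \cite{Mehlhorn}. Tour partitioning \cite{HR} gives a solution of cost at most $M:=2w(F)+2\Delta D/Q$. Thus $\opt\le M=\Os(\opt)$.

\paragraph{Tree decomposition.}
In time $2^{O(k)}n$ we compute a rooted binary tree decomposition $(T,\{B_t\})$ with $O(n)$ nodes, bags of size $O(k)$ and height $O(\log n)$ \cite{Korhonen,BH}. We speak of \emph{nodes} of $T$ and \emph{vertices} of $G$. The root has depth 1. Choose $J\ge1$ such that $h=2^J=O(\log n)$ bounds all depths, and put $I=2J+1$. Two passes over $T$ give all distances within bags. After that, any distance can be found in time $\Os(h)$ along a path of $T$.

\paragraph{Cells.}
Since $G$ has no $K_{k+2}$ minor, the following result applies.

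\begin{lemma}[\cite{KPR,FT}]\label{lem:kpr}
There is a random partition of $V$ into \emph{cells} such that each cell induces a connected subgraph, any two vertices of a cell are at distance at most $\delta$ in $G$, and each edge $e$ is cut with probability at most $\beta w(e)/\delta$, where $\beta=O(k^2)$. It is produced in $O(k)$ rounds. Each round cuts every current component into annuli of width $\Theta(\delta/k)$ around one of its vertices, with a uniformly random offset.
\end{lemma}

By a union bound, $u$ and $v$ lie in different cells with probability at most $\beta w(u,v)/\delta$. We draw one such partition. We write $d(C)$ for the demand in a cell $C$ and call $C$ \emph{occupied} if $d(C)>0$.

\paragraph{Cancelling cycles.}
Suppose the edges of a bipartite graph carry nonnegative values and prices per unit. By shifting value around cycles we can make the support a forest, without changing the total at any vertex or increasing the total price. With dynamic trees \cite{ST} this takes logarithmic time per edge: insert the edges one by one and cancel each cycle as it appears. The same method rounds a fractional flow with integer supplies and capacities to an integral one \cite{KP}. We also use a simple count. In a bipartite forest with $m$ vertices on one side, the vertices of degree at least two on the other side have total degree at most $2m$.

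\section{Structure Theorem}

We define plans and then show that some near-optimal plan has a short description at every bag.

\subsection{Plans}

A \emph{leg} $(u,y,v,y')$, where $0\le y\le y'\le Q$, has two \emph{ends}: a departure from the vertex $u$ at \emph{level} $y$, and an arrival at the vertex $v$ at level $y'$. Its \emph{allowance} is $y'-y$. The leg is \emph{in} the cell $C$ if $u,v\in C$, and it is a \emph{link} if $u$ and $v$ are in different cells. An arrival may be matched to a departure at the same vertex whose level is at least as high. The \emph{connection cost} of a multiset of legs is obtained by taking a maximum matching at each vertex $v$ and paying $w(r,v)$ for every unmatched end there.

A family describes a set of walks with common ends without saying how the load is divided among them.

\begin{definition}
A \emph{family} $f$ has a \emph{tier} in $\{1,\dots,I\}$, ends $u_f,v_f$, an integer $n_f\ge0$, and a directed multigraph $H_f$. The graph $H_f$ is connected, contains $u_f$ and $v_f$, has all its vertices in one cell, and becomes Eulerian when $n_f$ arcs $(v_f,u_f)$ are added. An arc $(u,v)$ has length $w(u,v)$, and we write $w_f=w(u_f,v_f)$.

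If $n_f\ge1$, then $f$ is a \emph{path family} and has a number $x_f\ge0$. If $n_f=0$, then $u_f=v_f$ and $f$ is a \emph{loop family} at $u_f$.

Each arc $(u,v)$ of $H_f$ is either \emph{plain} or a \emph{request} to a path family $g$ of lower tier with ends $(u,v)$. The \emph{amount} of this request is $x_g$. A vertex $u$ of $H_f$ may also carry \emph{shares}. A share has a nonnegative amount and refers either to the client $u$ or to a loop family of lower tier at $u$. We let $\load(f)$ be the total amount of the requests and shares in $H_f$.
\end{definition}

\begin{definition}
A \emph{plan} consists of families, links, and a set of \emph{certified} cells. Each family $f$ of tier $I$ is a path family that stands for $n_f$ copies of a leg $(u_f,y_f,v_f,y'_f)$, and it has $x_f=(1+\gamma^2)(y'_f-y_f)$. These copies and the links are the legs of the plan. We require:
\begin{itemize}
\item[(P1)] Each path family has $\load(f)\le n_fx_f$. If its tier is below $I$, it is requested at least $n_f$ times.
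\item[(P2)] The shares of each loop family add up to at least its load. The shares of each client $v$ add up to at least $d(v)$.
\item[(P3)] The allowances of the legs in each certified cell $C$ add up to at least $d(C)$.
\end{itemize}
The \emph{cost} of the plan is
\begin{equation}\label{eq:cost}
\sum_{\text{legs }(u,y,v,y')}w(u,v)\;+\;\sum_f\bigl(w(H_f)-n_fw_f\bigr),
\end{equation}
plus the connection cost, plus three fees: $2\Delta$ for each occupied cell that is not certified, $\gamma\delta$ for each leg, and $\zeta:=\gamma M/(Nh)$ for each arc of each $H_f$.
\end{definition}

The graph of a path family splits into $n_f$ walks from $u_f$ to $v_f$, so every term of \eqref{eq:cost} is nonnegative. The next theorem, proved in Section~\ref{sec:tours}, shows that it is enough to find a cheap plan.

\begin{theorem}\label{thm:round}
From a plan of cost $Z\le M$ we can compute a feasible solution of cost $(1+\Os(\gamma))Z+\Os(\gamma)\,\opt$. Up to a factor $\Os(\log^{O(1)}N)$, the time is linear in $N$ plus the number of families and shares.
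\end{theorem}

\subsection{Cutting the tours into legs}\label{sec:legs}

A node $t$ \emph{sees} its ancestor $s$ if, for some $0\le j\le J$,
\[
\dep(s)\equiv0\text{ or }1\pmod{2^j}\qquad\text{and}\qquad\dep(t)-\dep(s)\le2^j.
\]
Let $X_t$ be the union of the bags $B_s$ over the nodes $s$ that $t$ sees. Every node sees $O(J)$ nodes, itself included, and the nodes that see $s$ form a connected subtree containing $s$. Hence $(T,\{X_t\})$ is a tree decomposition whose largest bag has size $b=O(kJ)$.

We view a walk as a sequence of \emph{steps}. A step is either a \emph{hop} from $u$ to $v$, of length $w(u,v)$, or a pickup at the current vertex. A single step within a bag has \emph{tier} 0. A walk from $u$ to $v$ has tier $i$ if it is a concatenation of one or more walks of tier $i-1$ and, for each of them, some $X_t$ contains its two ends together with $u$ and $v$. A walk of tier $i$ also has tier $i+1$, and reversing a walk preserves its tiers.

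A \emph{traced walk} is a walk accompanied by a walk in $T$. At each moment it is at a node $t$ and at a vertex of $B_t$. It may make a step within $B_t$, or move to an adjacent node whose bag contains the current vertex. Whenever we cut a traced walk, we discard the parts that contain no step.

\begin{lemma}\label{lem:tiers}
Every traced walk is a concatenation of at most $4J$ walks of tier $I$.
\end{lemma}

\begin{proof}
An \emph{excursion} at $s$ is a traced walk that starts and ends at the node $s$ and stays in its subtree. We claim that it has tier $J-j+1$ if $2^j$ divides $\dep(s)$, and we use downward induction on $j$. If $j=J$, then $s$ is a leaf and all steps lie in $B_s$. Otherwise, let $\ell$ be the least multiple of $2^{j+1}$ that is at least $\dep(s)$. Cut the walk into maximal excursions at nodes of depth $\ell$ and single steps made at smaller depths. All these nodes see $s$, because $\ell-\dep(s)\le2^j$. This proves the claim. In particular, every excursion has tier $J+1$.

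Now cut the given walk at a visit to its highest node, of depth $q$. By reversal it suffices to split the first part into $2J$ walks of tier $I$. Suppose it starts at a node of depth $p$. Cutting at the first visit to each ancestor of that node gives excursions $E_p,E_{p-1},\dots,E_q$, where $E_i$ is at depth $i$.

For an interval $(a2^j,(a+1)2^j]$ of integers in $[q,p]$, call the concatenation of the corresponding excursions a \emph{$j$-block}. For $j\ge1$ it consists of two $(j-1)$-blocks, which end at the nodes of depths $a2^j+2^{j-1}+1$ and $a2^j+1$. The node where the block starts has depth $(a+1)2^j$ and sees both of them. By induction, a $j$-block has tier $J+1+j\le I$. Finally, $[q,p]$ is a disjoint union of at most $2J$ such intervals.
\end{proof}

We apply this to $\OPT$. After cancelling cycles between tours and clients, $\OPT$ has $O(\Delta N)$ pickups, each of an integer amount. A shortest path from a vertex of $B_t$ to a vertex of $B_{t'}$ meets the intersection of any two consecutive bags between $t$ and $t'$. So it can be traced with at most $2h$ hops and the same length. We fix such a tracing of $\OPT$, independently of the cells. It has $O(\Delta Nh)$ steps, and all its vertices are within $2\Delta$ of $r$.

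Each hop between different cells becomes a link. We split each remaining stretch by Lemma~\ref{lem:tiers}. The resulting walks and the links are the \emph{legs of $\OPT$}; they get their levels below. Let $\Lambda$ be their number. The expected number of links is at most $\beta\,\opt/\delta$, so
\begin{equation}\label{eq:legs}
\mathbb E[\Lambda]=\Os(\opt/\delta).
\end{equation}
Every occupied cell contains a leg, so there are at most $\Lambda$ occupied cells.

\subsection{Choosing the levels from short lists}

Let $R=8K^3$ and let $P$ be the least power of two that is at least $KRbh$. A \emph{float} is a number $a2^e$ with integers $0\le a\le2P$ and $|e|\le c'\log(NQP)$, where $c'$ is a large constant. Rounding a number in this range up or down to a float changes it by a factor of at most $1+1/P$. Positive integers round to positive integers, and integers up to $2P$ are floats.

The \emph{top node} of a vertex or a cell is the highest node $t$ such that $X_t$ meets it. Cells are connected, so the top node of a cell is an ancestor of the top nodes of its vertices. Let $c_t$ be the number of occupied cells whose top node is in the subtree of $t$. We call $t$ \emph{small} if $c_t\le P$ and \emph{big} otherwise. Let $T^*$ be obtained from $T$ by contracting each maximal subtree of small nodes to a leaf. Let $t(v)$ and $t(C)$ be the images in $T^*$ of the top nodes of $v$ and $C$.

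\begin{definition}
For $t\in T^*$, the \emph{terms} at $t$ and their \emph{ranks} are as follows. The number $Q$ and all floats have rank 1. If $t$ is a contracted leaf, then the demands $d(C)$ with $t(C)=t$ have rank 1. For $j\ge1$ and each big ancestor $s$ of $t$, the members of a list $L_j(s)$ have rank $j+1$.

Let $S_j(t)$ be the set of numbers in $[0,Q]$ that are signed sums of terms at $t$ of total rank at most $j$. To form $L_j(s)$, sort the multiset union of the sets $S_j(t(C))$ over the $c_s$ occupied cells below $s$, keep every $\lceil c_s/P\rceil$-th element, and add $0$ and $Q$.
\end{definition}

This is not circular, since $S_j$ uses only lists $L_i$ with $i<j$. Note that $S_j(s)\subseteq S_j(t)$ when $s$ is an ancestor of $t$.

\begin{lemma}\label{lem:size}
The sets $S_R(t)$ have size $(\log NQ)^{\Os(1)}$ and can all be computed in time $n(\log NQ)^{\Os(1)}$.
\end{lemma}

\begin{proof}
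Let $a_j=\max_t|S_j(t)|$. Then $a_0=1$ and $|L_j(s)|\le Pa_j+2$. So for some $A=P^{O(1)}\log NQ$ with $A>R$, every node has at most $Aa_i$ signed terms of rank $i+1$. Choosing the first term of a sum gives $a_j\le1+\sum_{i<j}Aa_ia_{j-1-i}$, and by induction $a_j\le A^{2j}$ for $j\le R$. The time bound follows because $\sum_sc_s\le nh$.
\end{proof}

Let $L\subseteq[0,Q]$ be a finite set containing $0$ and $Q$. A \emph{gap} of $L$ is an open interval between consecutive members. To \emph{widen} an end to $L$ means to round its level to $L$, upwards for an arrival and downwards for a departure. Widening never decreases an allowance.

\begin{lemma}\label{lem:widen}
Suppose we widen some matched pairs at one vertex to $L$, and each gap contains the arrival levels of at most $g$ of them. Then all but $g$ of these pairs can be rematched among themselves.
\end{lemma}

\begin{proof}
We may take $g$ to be an integer. A pair becomes invalid only if both its levels lie in the same gap. Sort the invalid pairs by gap. Match the arrival of the $i$-th pair to the departure of the $(i+g)$-th, which lies in a later gap.
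\end{proof}

The \emph{quota} of a leg of $\OPT$ is the demand it picks up, rounded down to a float. An occupied cell is \emph{hard} if its top node is small and it contains at most $K$ legs. There are at most $h\Lambda/P$ big nodes, and each is the top node of at most $b$ cells. Hence at most $2\Lambda/K$ occupied cells are not hard.

\begin{lemma}\label{lem:levels}
The legs of $\OPT$ can be given levels such that:
\begin{enumerate}
\item[(a)] the allowance of every leg is at least its quota;
\item[(b)] the allowances of the legs in each hard cell $C$ add up to at least $d(C)$;
\item[(c)] at most $K+2$ distinct levels occur at each vertex $v$, and they all belong to $S_R(t(v))$;
\item[(d)] the connection cost is $\Os(\Lambda/K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{junction} consists of the arrival of one leg and the departure of the next leg on the same tour. Match these two ends, and let their common level be the demand the tour has picked up so far. An end in no junction is \emph{loose}. Loose departures get level $0$ and loose arrivals get level $Q$. Now (a) and (b) hold and the connection cost is zero. Losing one matched pair costs at most $4\Delta$, so for (d) it suffices to lose $O(\Lambda/K)$ pairs.

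\smallskip\emph{Step 1: removing cycles.}
The \emph{slack} of a leg is its allowance minus its quota. In each hard cell, the legs of positive slack, if there are any, form one \emph{group}, the group of that cell. Every other leg is a group by itself. Let $\Gamma$ be the multigraph whose vertices are the groups and whose edges are the junctions.

Suppose $\Gamma$ has a simple cycle, possibly of length one or two, and orient it. Add $z$ to the level of each junction that it traverses in the direction of the tour, and subtract $z$ from the level of its other junctions. At each group on the cycle, the leg by which the cycle enters loses $z$ of its allowance, and the leg by which it leaves gains $z$. So the total allowance of every group is unchanged. The legs of a tour form a path, so at some group these two legs differ. Increase $z$ until a positive slack becomes zero. This preserves (a) and (b), and the levels stay in $[0,Q]$ because they remain nondecreasing along each tour. The number of legs of positive slack in hard cells decreases. We recompute the groups and repeat until $\Gamma$ is a forest.

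From now on the groups are fixed. We maintain (a) and, for each hard cell $C$,
\begin{equation}\label{eq:cell}
\sum_{\text{legs in the group of }C}\text{allowance}\;+\sum_{\text{other legs in }C}\text{quota}\;\ge\;d(C).
\end{equation}
Together they imply (b).

\smallskip\emph{Step 2: making the trees small.}
Root each tree of $\Gamma$. Going upwards, delete the parent junction of a group whenever its remaining subtree has at least $K$ groups. The two ends become loose, with levels $Q$ and $0$. This loses at most $\Lambda/K$ pairs. A group has at most $2K$ ends, so every remaining tree has at most $2K^2$ groups.

Give each loose end rank 1. Give the parent junction of a group the rank $K+2$ plus the sum of the ranks of the other ends of that group. Ranks increase strictly towards the root and are at most $(3K+2)\cdot2K^2\le R$.

A group that is not the group of a hard cell is a single leg. So, walking down from a junction $q$, we follow a path until it stops or reaches the group of a hard cell. In the second case we call that cell the \emph{witness} of $q$. Junctions of equal rank have disjoint subtrees, and hence distinct witnesses.

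\smallskip\emph{Step 3: moving the levels into the lists.}
For $j=1,\dots,R$ we process the junctions of rank $j$. We keep the following invariant for a processed junction of rank $j$ at a vertex $v$.
\begin{quote}
If it has no witness, its levels are signed sums of at most $j$ floats and copies of $Q$. If it has a witness $C$, its levels lie in $S_j(p)$ for a common ancestor $p$ of $t(v)$ and $t(C)$.
\end{quote}
In both cases its levels lie in $S_j(t(v))$.

Let $q$ be a junction of rank $j$ at $v$. The other ends of the group below $q$ are loose or already processed. Move the level of $q$ so as to decrease the allowance of this group's leg at $q$, as far as (a) and \eqref{eq:cell} permit. The leg on the other side of $q$ only gains allowance. One of the two constraints is now tight, and it determines the new level.

Suppose the group is that of a hard cell $C$. The new level is a signed sum of other levels of the group, at most $K$ quotas, and possibly $d(C)$. Every $u\in C$ has $t(u)=t(C)$. So the level lies in $S_j(t(C))$ and the invariant holds.

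Otherwise the group is a single leg whose other end is at some vertex $u$. The new level is the level of that end plus or minus a float. If there is no witness we are done. If the witness is $C$, the new level lies in $S_{j-1}(p)$ for a common ancestor $p$ of $t(u)$ and $t(C)$. The vertices $u$ and $v$ share a bag, so $t(u)$, $t(v)$ and $p$ lie on one root path. If $p$ is an ancestor of $t(v)$, the invariant holds. If not, then $t(v)$ is a proper ancestor of $p$, so it is big and $C$ is below it. In this case we widen both ends of $q$ to $L_{j-1}(t(v))$, which gives the invariant with $t(v)$ in place of $p$.

Consider the junctions of rank $j$ that are widened at $v$. Each had its level in $S_{j-1}(t(C))$ for its own witness $C$. So these levels are distinct elements of the multiset from which $L_{j-1}(t(v))$ was formed, and each gap contains at most $c_{t(v)}/P$ of them. By Lemma~\ref{lem:widen} we lose at most that many pairs. A node is the top node of at most $b$ vertices, and $\sum_tc_t\le h\Lambda$. The loss over all $v$ and $j$ is therefore at most $Rbh\Lambda/P\le\Lambda/K$.

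\smallskip\emph{Step 4: few levels per vertex.}
Suppose there are $e_v$ ends at $v$. Sort their levels, keep every $\lceil e_v/K\rceil$-th one together with $0$ and $Q$, and widen all ends at $v$ to this set. This gives (c). By Lemma~\ref{lem:widen} it loses at most $\sum_ve_v/K=2\Lambda/K$ pairs.
\end{proof}

\subsection{Changing $\OPT$ to a near-optimum structured plan}

\begin{definition}
A plan is \emph{structured} if:
\begin{itemize}
\item[(S1)] Its levels satisfy condition (c) of Lemma~\ref{lem:levels}.
\item[(S2)] The two ends of each leg and of each family share a bag $X_t$. For each arc or share of $H_f$, some $X_t$ contains its vertices together with $u_f$ and $v_f$.
\item[(S3)] Each tier below $I$ has at most $2K$ path families with given ends, and at most one loop family at each vertex.
\item[(S4)] Each certified cell has a small top node and contains at most $K$ legs.
\end{itemize}
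\end{definition}

\begin{theorem}[Structure Theorem]\label{thm:struct}
There is a structured plan with $\Lambda$ legs and cost $(1+\Os(\gamma))\,\opt+\Os(\gamma\delta)\Lambda$. Its graphs $H_f$ have total length $O(I\,\opt)$ and $O(I\Delta Nh)$ arcs. Each positive amount in them lies between $\Omega(1/(\Delta Nh))$ and $D$. Each family of tier $I$ has $\load(f)\le(1+1/P)\,n_f(y'_f-y_f)$.
\end{theorem}

\begin{proof}
Use the levels of Lemma~\ref{lem:levels} and certify the hard cells. For each leg in a cell, fix its recursive decomposition into \emph{pieces} of tiers $I,I-1,\dots,0$. The load of a piece is the demand it picks up. Each piece of tier at least 1 has a \emph{skeleton}. At tier 1 it consists of the hops of the piece, as plain arcs, and its pickups, as shares. At higher tiers it has one arc for each child piece, joining the ends of that child. We call this arc the \emph{slot} of the child.

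Fix a tier $1\le i<I$ and vertices $u,v$. Let $p_1,\dots,p_a$ be the pieces of tier $i$ from $u$ to $v$, in order of nondecreasing load, and let $g=\lfloor a/K\rfloor$. If $g=0$, each piece becomes a path family with $n_f=1$ and $x_f$ equal to its load, and its own slot requests it.

If $g\ge1$, divide the list into at most $2K$ blocks of $g$ consecutive pieces, where only the first block may be shorter. Every block except the last becomes a path family $f$. Here $H_f$ is the union of the skeletons, $n_f$ is the number of pieces, and $x_f$ is their average load. The skeletons of the last block are closed by plain arcs $(v,u)$ and added to the loop family of tier $i$ at $u$.

For $j\le a-g$, the slot of $p_{j+g}$ requests the family of $p_j$. The amount is at most the load of $p_{j+g}$, which lies in the next block. The first $g$ slots stay plain. At the start of each slot we put a share of the loop family, large enough to bring the total amount of the slot up to the load of its original piece. Each path family is requested exactly $n_f$ times, so these shares add up to exactly the load of the last block.

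In this way the total amount on every skeleton equals the load of its piece. Finally, the legs in a cell with the same $(u,y,v,y')$ form one family of tier $I$, whose graph is the union of their skeletons. Lemma~\ref{lem:levels}(a) gives the stated bound on its load. Conditions (P1)--(P3) and (S1)--(S4) hold, with (S2) coming from the definition of tiers.

The pieces of each tier partition the steps that are not links. This gives the bounds on length and on the number of arcs. Every amount is a fraction whose denominator is at most the number of steps, which gives the bound on amounts.

In \eqref{eq:cost}, a piece from $u$ to $v$ contributes the length of its skeleton minus $w(u,v)$, and a further $2w(u,v)$ if it went to a loop family. Without these further terms the sum telescopes to $\opt$. They add at most $2\,\opt/K$ per tier. The fees for arcs are $\Os(\gamma)\,\opt$. The connection cost and the other fees are $\Os(\Lambda/K)=\Os(\gamma\delta)\Lambda$.
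\end{proof}

\section{Dynamic Program}\label{sec:dp}

The dynamic program runs on $(T,\{X_t\})$ and handles three kinds of \emph{objects}: vertices, occupied cells and potential families. A potential family is named by a tier, two ends $u,v$ that share a bag, and an index. Below tier $I$ there are $2K+1$ indices. At tier $I$ the index selects one of the $K+2$ levels at $u$ and one at $v$. If $u$ and $v$ lie in different cells, only tier $I$ is allowed, and the name stands for $n_f$ links with no graph.

The \emph{territory} of a vertex or cell is the set of nodes $t$ such that $X_t$ meets it. The territory of a family is the set of nodes whose bag contains both its ends. Territories are connected subtrees. An object is \emph{active} on its territory, and $\Os(1)$ objects are active at each node. For a family $f$, let $X_{t,f}$ be the part of $X_t$ in the cell of $f$.

A \emph{state} at $t$ holds the following data for the active objects. All multiplicities are integers that are floats.
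\begin{enumerate}
\item \emph{Parameters.} For a vertex $v$, these are $K+2$ levels from $S_R(t(v))$. For a cell with a small top node, we record whether it is certified. For a family, we record whether it exists, the multiplicity $n_f$, and below tier $I$ a float $x_f$.
\item \emph{Contents.} For a family $f$, these are the parts of $H_f$ placed at $t$, all within $X_{t,f}$. They consist of a set of plain arcs, a multiplicity for each possible request, and a float amount for each possible share.
\item \emph{Interface.} For a family $f$, this is a multiset $\phi_{f,t}$ of arcs within $X_{t,f}$. It summarizes the net flow of $H_f$ in the subtree of $t$.
\item \emph{Components.} For a family $f$, consider the graph formed by $u_f$, $v_f$ and the contents placed in the subtree of $t$. We record which vertices of $X_{t,f}$ it contains and how its components partition them.
\item \emph{Counters.} These are sums over the subtree of $t$. The load of each family is a float rounded \emph{up}. The following are floats rounded \emph{down}: the number of requests to each path family, the total share of each loop family and client, and the numbers of arrivals and departures at each vertex and level. The total allowance in a certified cell $C$ is exact, and must be a sum of at most $K$ differences of members of $S_R(t(C))$.
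\end{enumerate}
The legs of a name of tier $I$ are counted at the highest node of its territory.

The entry $\mathbf A[t,\sigma]$ is the least total charge in the subtree of $t$, over all consistent choices of states that have $\sigma$ at $t$. Consistency and charges, defined next, involve only a node and its children. So the table can be filled from the leaves up.

\subsection{Checking Consistency}

The state at $t$ must agree with those of its children on the parameters of common objects. Each counter must equal the contribution of $t$ plus the counters of the children, rounded as specified. The components must be those obtained by merging the children's components with the contents at $t$, and no component of an active family may disappear from the bag.

At the highest node of a territory we test (P1)--(P3) for its object, using the counters. For a family with a graph we also require there that only one component remains and that $\phi_{f,t}$ consists of $n_f$ copies of $(u_f,v_f)$.

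The \emph{divergence} of a multiset of arcs is the vector of out-degrees minus in-degrees. For each active family $f$, the node $t$ adds \emph{repair arcs} to $H_f$. These are plain arcs within $X_{t,f}$. Together with the arcs placed at $t$ and the interfaces of the children, they must have the same divergence as $\phi_{f,t}$. We take a cheapest such multiset, where an arc $(u,v)$ has \emph{price} $w(u,v)+\zeta$. This is a minimum cost flow problem on at most $b$ vertices.

The node $t$ is charged the price of all arcs placed or added at $t$. The remaining terms of the cost are charged at the highest node of the relevant territory. For the connection cost we charge $w(r,v)$ for every end at $v$, and we refund $2w(r,v)$ for each pair of a maximum matching computed from the counters of $v$.

\begin{lemma}\label{lem:sound}
Every consistent choice of states yields a plan whose cost is at most the total charge.
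\end{lemma}

\begin{proof}
Let $H_f$ consist of all contents and repair arcs of $f$. The divergence equations telescope, so $H_f$ has the divergence of $n_f$ arcs $(u_f,v_f)$. Its ends, requests and shares lie in one component. Any other component is balanced and consists of repair arcs, and we delete it. Every counter errs in the safe direction, so (P1)--(P3) hold and the refunded matchings exist.
\end{proof}

\begin{lemma}\label{lem:complete}
Some consistent choice of states has total charge $(1+\Os(\gamma))\,\opt+\Os(\gamma\delta)\Lambda$.
\end{lemma}

\begin{proof}
Take the plan built in Theorem~\ref{thm:struct}, and place each arc and share at a node given by (S2). All numbers below are within the range of floats. Let $\eta=(1+1/P)^{h+1}=1+O(1/K)$. Rounding the contributions to a sum and then accumulating them in a counter changes the sum by a factor of at most $\eta$.

\smallskip\emph{Multiplicities.}
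At each node, round the multiplicity of each request down to a float and make the remaining copies plain. For a path family below tier $I$, decrease $n_f$ to the final value of its request counter. At tier $I$, and for links, round $n_f$ down to a float. Each new value is a positive integer and at least $1/\eta$ times the old one. The legs in certified cells do not change, since $K\le2P$.

If $u_f\ne v_f$, restore the Eulerian condition by adding a plain arc $(v_f,u_f)$ for each unit by which $n_f$ decreased. This raises the cost by $O(1/K)$ times the total price of all arcs, and that price is $\Os(\opt)$. The counters of the vertices miss $O(\Lambda/K)$ of the original ends, which adds $\Os(\Lambda/K)$ to the charge for connections.

\smallskip\emph{Amounts.}
In this plan, families of tier 1 refer only to clients, and families of tier $i>1$ refer only to tier $i-1$. Multiply all amounts that occur in families of tier $i$ by $\eta^{3i-1}$ and round them up to floats. Shares with the same target in the same family and node are merged first. The tests for clients are then satisfied.

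The load counter of a family of tier $i$ is at most $\eta^{3i+1}$ times its original load. If $i<I$, its number $x_f$, or each of its shares, has grown by a factor of at least $\eta^{3i+2}$. This covers the factor $\eta$ lost in $n_f$ or in the share counter. For $i=I$, the last bound of Theorem~\ref{thm:struct} shows that the test holds if $\eta^{3I+3}\le1+\gamma^2$. This is true because $K=\gamma^{-4}$.

\smallskip\emph{Interfaces.}
The arcs of $H_f$ placed in the subtree of $t$ have zero divergence outside $X_t$. Hence they split into cycles and paths between vertices of $X_{t,f}$. Replace each path by one arc and round the multiplicities down to get $\phi_{f,t}$. At the highest node of the territory use the prescribed interface. The arcs lost in rounding at $t$ have at most $1/P$ times the price of the arcs placed in its subtree.

As the set of plain arcs at $t$, take one copy of each plain arc placed there. The tests on components then hold. One valid choice of repair arcs consists of the other copies, the arcs lost from the children's interfaces, and the reversals of the arcs lost from $\phi_{f,t}$. So rounding the interfaces adds at most $2h/P\le2/K$ times the total price.
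\end{proof}

\subsection{Time Complexity}

A state has $\Os(1)$ entries. By Lemma~\ref{lem:size}, each entry has $(\log NQ)^{\Os(1)}$ possible values. Trying all triples of states at a node and its children therefore fills the table in time $n(\log NQ)^{\Os(1)}$. The resulting plan has $\Os(n)$ families and shares.

\begin{proof}[Proof of Theorem~\ref{thm:split}]
For each of the $O(\log N)$ instances with bounded distances, draw the cells, compute the lists and run the dynamic program. Let $Z$ be the least total charge. By Lemma~\ref{lem:complete} and \eqref{eq:legs}, $\mathbb E[Z]\le(1+\Os(\gamma))\,\opt$. If $Z>M$, return the solution from tour partitioning. Otherwise apply Lemma~\ref{lem:sound} and Theorem~\ref{thm:round}. The expected cost is $(1+\Os(\gamma))\,\opt\le(1+\eps)\,\opt$, and the total time is $N(\log NQ)^{\Os(1)}$.
\end{proof}

\section{Turning a Plan into Tours}\label{sec:tours}

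In this section we prove Theorem~\ref{thm:round}. Let $\theta=1/(1+\gamma^2)$. We first serve a $\theta$ fraction of every demand, and then the rest. Pickups may be fractional until the last step.

\subsection{The initial tours}

Multiply all amounts and all numbers $x_f$ by $\theta$. Decrease the shares of each client $v$ until they add up to exactly $\theta d(v)$. Then treat the tiers in increasing order. For a loop family, decrease its shares until they add up to its load. For a path family, set $x_f=\load(f)/n_f$ and, below tier $I$, make all but $n_f$ of its requests plain. Amounts only decrease, so the inequalities for the higher tiers remain valid. Delete all shares of amount zero and all families of load zero, making their requests plain and keeping their legs. None of this raises the cost.

Regard each leg of a family $f$ of tier $I$ as a request to $f$, with amount $x_f\le y'_f-y_f$. The other legs have amount zero. The \emph{reserve} of a leg is its allowance minus its amount. Every family now passes on its load exactly, so the amounts of the legs in a cell $C$ add up to $\theta d(C)$. By (P3),
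\begin{equation}\label{eq:reserve}
\text{the reserves in a certified cell $C$ add up to at least }(1-\theta)\,d(C).
\end{equation}

Join the legs into chains using a maximum matching at each vertex. Levels never decrease along a chain. So the allowances on an open chain add up to at most $Q$, and those on a closed chain are zero. Discard the closed chains and the chains that have no leg in an occupied cell. Connect both ends of each remaining chain to $r$. This gives $m$ tours. Each has length at least $2(1-\delta)\ge1$, so $m\le Z$.

\subsection{Expanding the families}

We expand the tiers $I,I-1,\dots,1$ in turn, moving the contents of the families onto the tours. \emph{The total amount on each tour never changes.}

In this process we allow a path family $f$ to have shares too, located at $u_f$. To \emph{cancel} a request is to replace it by a plain arc and a share of the same amount. For each family that is not yet expanded, its requests and shares always add up to its load. When we reach its tier, they all lie on the tours. We track the cost by
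\[
\Psi=(\text{length of the tours})+\sum_{f\text{ not expanded}}\Bigl(w(H_f)-n_fw_f+2w_f\cdot\#\{\text{cancelled requests to }f\}\Bigr).
\]
Initially $\Psi$ is at most $Z$ minus the fees. Substituting a walk of $f$ for a request does not change $\Psi$. Each cancelled request pays for closing one walk of $f$ with an arc $(v_f,u_f)$ and inserting it into a tour. Recall that $w_f\le\delta$. A tier is expanded in three steps.

\paragraph{Forming batches.}
Split the graph of each path family $f$ of this tier into $n_f$ walks from $u_f$ to $v_f$, assigning each share to one visit of its vertex. The load of a walk is its total amount, and the average load is $x_f$. Let $q\le n_f$ be the number of remaining requests to $f$, and let $a=1/\gamma$. A \emph{batch} will consist of at most $a^2$ requests and equally many walks, of average load at most $x_f$.

If $q<a^2$, the requests and the $q$ lightest walks form one batch. Otherwise cancel fewer than $a\le\gamma q$ requests, so that $a$ divides the new $q$. Write the $q$ lightest walks, in order of nonincreasing load, into $a$ rows of length $q/a$. Replace the walks of the first row by plain arcs. Every entry of a later row is at most the average of the original row above it. So each column has load at most $ax_f$, and it forms a batch with $a$ of the requests. The cancellations and the first row raise $\Psi$ by at most $4\gamma qw_f$. Over all families this is $O(\gamma\Psi)$, since the requests lie on the tours.

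Lower the amount of each request to the average load of its batch, and turn the difference into a share of $f$. Walks that belong to no batch are \emph{spare}.

\paragraph{Assigning the walks of the batches.}
The vector of amounts of a batch lies in the convex hull of the permutations of its walk loads. This polytope is a permutahedron, and each of its edges is parallel to a difference of two unit vectors. Suppose the vector is not a vertex. Then there are two requests between which we can transfer amount, in either direction, while staying in the smallest face containing the vector. Transferring as much as possible reaches a face of lower dimension. Represent this choice by one edge between the tours that hold the two requests.

If the edges of the batches contain a cycle, possibly of length one or two, transfer the same amount around it until one of the faces shrinks. Then choose a new edge for that batch, unless it has reached a vertex. The total on each tour is unchanged. When no cycle remains, fewer than $m$ batches are not at a vertex. We cancel their requests and declare their walks spare. This raises $\Psi$ by at most $2\delta a^2m=2\gamma m$. In every other batch the amounts are a permutation of the loads, and we replace each request by the corresponding walk.

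\paragraph{Assigning the shares.}
Close the spare walks of each path family $f$ and concatenate them at $u_f$. For a loop family take an Euler tour. In both cases we get a closed walk whose load equals the total of the shares of $f$. Cut it into \emph{loops} at $u_f$ by making a detour to $u_f$ whenever the length since the last cut reaches $\delta/\gamma$. Each loop has length $O(\delta/\gamma)$, and the detours add $O(\gamma\Psi)$.

Distribute the loads of the loops of $f$ greedily over the shares of $f$, splitting where necessary. Over all families of the tier, this is a fractional assignment of loops to tours. Cancel its cycles. A loop assigned to a single tour is inserted into that tour, at one of its shares of $f$.

The other loops have at most $2m$ incidences with tours. For each such loop, cancel all requests on it, so that it carries only shares. Divide it into consecutive parts with the assigned amounts, splitting a share where needed. Insert each part into its tour, joined to $u_f$ at both ends. This raises $\Psi$ by $O(m\delta/\gamma)$.

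\medskip
Each tier thus raises $\Psi$ by $O(\gamma)(\Psi+Z)$. After the last tier, $\Psi$ is the length of the tours, and it has grown by $\Os(\gamma)Z$ in total. The tours now carry only shares of clients, and those of $v$ add up to $\theta d(v)$.

\subsection{Serving the remaining demand}

For each occupied cell $C$ that is not certified, add $\lceil(1-\theta)d(C)/Q\rceil$ empty tours to a client in $C$, each with reserve $Q$. Since $1-\theta\le\gamma^2$, they cost at most the fees for these cells plus $2\Delta\gamma^2D/Q$. Now \eqref{eq:reserve} holds for every occupied cell, and there are $m'=O(Z+\opt)$ tours.

Each leg in a cell has become a walk within that cell. Cut these walks into \emph{chunks} of length at most $2\delta$. If the plan has $\Lambda'$ legs, at most $\Lambda'+\Psi/\delta$ chunks are needed. Multiply all shares by $1/\theta$, so that the chunks serve all the demand. Assign a $\theta$ fraction of the load of each chunk to its own tour. Distribute the rest greedily over the reserves in its cell, which is possible by \eqref{eq:reserve}. Each tour receives at most its initial amounts plus its reserves, and hence at most $Q$.

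For each chunk, take the fraction of its load that is assigned to tours other than its own, and let $\Phi$ be the sum of these fractions. Then $\Phi\le\gamma^2(\Lambda'+\Psi/\delta)$, and $\Phi$ is linear in the assignment. Cancel cycles without increasing $\Phi$. Afterwards at most $\Phi$ chunks are assigned entirely to one other tour, and the split chunks have at most $2m'$ incidences with tours.

A tour that receives load from a chunk passes through the cell of that chunk. So it can visit the whole chunk by a detour of length at most $4\delta$. These detours cost at most
\[
4\delta\bigl(\gamma^2(\Lambda'+\Psi/\delta)+2m'\bigr)=O(\gamma)(Z+\opt),
\]
where we used that the fees give $\gamma\delta\Lambda'\le Z$. All demand is now assigned fractionally to tours that visit it, with at most $Q$ on each tour. Demands and capacities are integers, so flow rounding makes the assignment integral without changing the tours. The total cost is $(1+\Os(\gamma))Z+\Os(\gamma)\,\opt$.

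It remains to bound the time. Since $Z\le M=\Os(N)$, the fees limit the plan to $\Os(Nh)$ arcs and legs. Each tier creates only a constant number of new arcs and shares per request, loop and tour, and it creates no new requests. The number of edges chosen for a batch is at most its size, and each takes time $\Os(1)$ to find. All cycles are cancelled with dynamic trees. This completes the proof of Theorem~\ref{thm:round}. \qed

\section{Extension to a Deterministic Scheme}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
We first bound $N$, as in \cite{ACL,JS}. In some optimal solution the incidences between tours and clients form a forest, so fewer than $n$ tours serve more than one client. Among the tours that serve only $v$, all but one may be assumed full. Hence, if $d(v)>nQ$, some optimal solution has a full tour that serves only $v$. Removing such tours, with one division per client, leaves $d(v)\le nQ$ and $N\le n+n^2$.

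The algorithm makes two random choices. The offset $\xi$ gives at most $n+1$ different groupings, and we try them all. The randomness of the cells is used only in \eqref{eq:legs}. Let $\mu=N^{-3}$ and $p_e=\beta w(e)/\delta+\mu$. The hops of $\OPT$ correspond to $\Os(N^2h)$ edge traversals. So \eqref{eq:legs} still holds if each edge $e$ is cut with probability $O(p_e)$. We use multiplicative weights to build a short list of partitions whose uniform distribution has this property, and we try every partition in the list.

Given any weights $\nu_e\ge0$, choose the best offset in each round of Lemma~\ref{lem:kpr}. This gives, in polynomial time, a partition whose cut edges have weight at most $\sum_ep_e\nu_e$. Let $z_e$ be the number of partitions chosen so far that cut $e$. Put $\alpha_e=\mu/p_e\le1$ and $W=\sum_e(1+\alpha_e)^{z_e}$. Choose the next partition with $\nu_e=\alpha_e(1+\alpha_e)^{z_e}$. Then $W$ grows by at most $\mu W$. After $\ell=\lceil\mu^{-1}\ln(2|E|)\rceil$ partitions,
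\[
2^{\alpha_ez_e}\le W\le|E|\,e^{\mu\ell}\le e^{2\mu\ell}.
\]
Hence $z_e\le3p_e\ell$ for every edge, as required.
\end{proof}

\section{Conclusion}

Unit demand CVRP with arbitrary capacity has an EPTAS parameterized by treewidth, and with randomization it runs in almost linear time. We have not settled three further questions.

For splittable demands our states store the binary exponents of loads. So when $Q$ is completely unrestricted, our running time is only quasi-polynomial in the length of the input. Can the dependence on $Q$ be removed?

Our dependence on $1/\eps$ is doubly exponential, because of the distance ratio $\Delta$. Is a single exponential enough?

Finally, we do not know whether planar or minor-free graphs admit an EPTAS for arbitrary capacity. Planar graphs embed into treewidth $O(\log n/\eps)$ \cite{Le}, but our bound is polynomial only up to treewidth $(\log n)^c$ for a small $c$.

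\end{document}
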